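\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}{Weak Galerkin Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bu}{{\bf u}}\newcommand{\bv}{{\bf v}}\newcommand{\bw}{{\bf w}}
\newcommand{\by}{{\bf y}}\newcommand{\bz}{{\bf z}}\newcommand{\bq}{{\bf q}}
\newcommand{\br}{{\bf r}}\newcommand{\bs}{{\bf s}}\newcommand{\bn}{{\bf n}}
\newcommand{\bbf}{{\bf f}}\newcommand{\bg}{{\bf g}}
\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\T}{{\mathcal T}}\newcommand{\M}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}\newcommand{\cH}{{\mathcal H}}
\newcommand{\Q}{{\mathbb Q}}\newcommand{\pT}{{\partial T}}
\newcommand{\jump}[1]{[\![#1]\!]}
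\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\lev}{lev}\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}

\title{A stabilizer free, pressure robust, and instance optimal adaptive weak Galerkin method for the Stokes equations on polytopal meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We equip the stabilizer free, pressure robust weak Galerkin method of Mu, Ye and Zhang with an error estimator and D\"orfler marking, and prove that the resulting adaptive method converges linearly and is instance optimal for the velocity. At every step its error is bounded by a constant times the best approximation error of the velocity, plus data oscillation, over all meshes of comparable size. The pressure and the viscosity affect neither the constant nor the meshes. The result holds on hierarchical polytopal meshes in two and three dimensions, for every degree $k\ge1$ and every marking parameter $0<\theta<1$. The proof does not use nested spaces, quasi-orthogonality or discrete reliability. It rests on a commutator estimate for Haar multipliers. The same argument shows that the standard conforming adaptive method for the Poisson equation is instance optimal in every dimension, for every degree and every $0<\theta<1$.
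\end{abstract}

\section{Introduction}

This paper is concerned with the adaptive solution of the Stokes problem on a bounded, connected Lipschitz polytope $\Omega\subset\mathbb R^d$, $d=2,3$: find a velocity $\bu$ and a pressure $p$ with
\begin{align}
-\nu\Delta\bu+\nabla p&=\bbf\quad\text{in }\Omega,\label{pde1}\\
\nabla\cdot\bu&=0\quad\text{in }\Omega,\\
\bu&=0\quad\text{on }\partial\Omega.\label{pde3}
\end{align}
The viscosity $\nu>0$ is constant. We assume $\bbf\in H(\curl;\Omega)$, as is usual for pressure robust estimators \cite{LMS}, and assume nothing about the solution beyond $(\bu,p)\in[H^1_0(\Omega)]^d\times L^2_0(\Omega)$.

Mu, Ye and Zhang \cite{MYZ} combined the weak gradient of \cite{YZ} with Linke's velocity reconstruction \cite{Linke}. Their weak Galerkin (WG) method on polytopal meshes has no stabilizer, and its velocity error is at most $Ch^{k+1}|\bu|_{k+2}$, whatever $p$ and $\nu$ are. Corners and edges usually rule out this regularity, and easy local refinement is one of the reasons given in \cite{MYZ} for using polytopes. It is therefore natural to ask whether such a method can find by itself a mesh that is nearly the best one for the velocity, spending no cells on the pressure.

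Adaptive methods with D\"orfler marking \cite{Dorfler} are known to converge at optimal rates in many situations \cite{BDD,Stev07,CKNS,CFPP}. This theory has three restrictions.

The first is that it needs some form of orthogonality between successive discrete solutions. For nested spaces this follows from inf-sup stability, which gives optimal rates for the combined velocity and pressure error of Taylor--Hood elements \cite{Feischl}. Polytopal spaces are not nested. Optimal rates have been proved for interior penalty methods with hanging nodes \cite{BN} and for virtual elements on triangles with hanging nodes \cite{AVEM}. Both proofs take the stabilization so large that the method is close to a conforming one, which is not possible for a stabilizer free scheme. Pressure robust estimators are available on simplicial meshes \cite{LMS,DWZ}, but we know of no optimality theorem for them.

The second restriction is that the marking parameter $\theta$ must lie below an unknown threshold. Diening and Kreuzer \cite{DK} showed that the axioms of \cite{CFPP} do not suffice to remove this condition.

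The third is that the conclusion concerns rates. The stronger property of \emph{instance optimality} compares each computed mesh with the best mesh of comparable size. Without coarsening, it was proved by Diening, Kreuzer and Stevenson \cite{DKS} for linear elements, and then extended to Crouzeix--Raviart elements, including the Stokes problem \cite{KS}, and to higher order \cite{IP}. These results concern triangles in two dimensions and a modified maximum marking strategy.

We remove all three restrictions. Let $N(\T)$ be the number of cell splittings that produce a mesh $\T$. For $k\ge1$ and $0<\theta<1$, Theorem~\ref{thm:main} shows that the adaptive WG velocities $\bu_\ell$ on the meshes $\T_\ell$ converge linearly and satisfy
\[
\|\nabla\bu-\nabla_w\bu_\ell\|^2\le C\min_{N(\cS)\le N(\T_\ell)/C}\ \sum_{K\in\cS}\Big(\min_{\bv\in[P_{k+1}(K)]^d}\|\nabla(\bu-\bv)\|_K^2+\osc_K^2\Big).
\]
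The oscillation involves only $\nu^{-1}\curl\bbf=-\curl\Delta\bu$. The competing meshes $\cS$ may have any number of hanging nodes, and the competing polynomials need not be continuous or divergence free.

The main step is to show that, up to a small remainder, the estimator on a set of cells is controlled by the best approximation error on cells that are close to it in both position and scale. We obtain this by applying a slowly varying Haar multiplier to the error. The proof of the required commutator estimate uses the almost diagonal technique of Frazier and Jawerth \cite{FJ}; decay in position and scale is also the basis of adaptive wavelet methods \cite{CDD}. The reduction to cellwise best errors follows Veeser \cite{Veeser}. The counting of marked cells refines Stevenson's argument \cite{Stev07} by the penalized trees familiar from cost-complexity pruning \cite{CART}.

The paper proceeds as follows. Section~\ref{sec:prelim} describes the meshes, the spaces and the reconstruction. Section~\ref{sec:scheme} states the adaptive method, and Section~\ref{sec:main} contains the main results. Section~\ref{sec:conf} treats conforming elements, and Section~\ref{sec:concl} concludes.

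\section{Preliminary}\label{sec:prelim}

We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. Unless stated otherwise, constants depend only on $\Omega$, $k$ and the constants in (M1)--(M3) below. They never depend on $\nu$ or $\bbf$. All norms $\|\cdot\|$ are $L^2$ norms, and $\overline g_K$ is the mean of $g$ over $K$.

\subsection{Polytopal Meshes}\label{sec:mesh}

Fix $0<\rho<1$ and partitions $\cP_0,\cP_1,\dots$ of $\Omega$ into polytopes, called cells. Each $K\in\cP_j$ has level $\lev K=j$ and is the union of at least two cells of $\cP_{j+1}$, its children. We assume:
\begin{itemize}
\item[(M1)] Each $K\in\cP_j$ has diameter $h_K\lesssim\rho^j$ and is star-shaped with respect to a ball of radius $\gtrsim\rho^j$.
\end{itemize}
A \emph{mesh} $\T$ is obtained from $\T_0=\cP_0$ by splitting finitely many cells into their children. It is determined by the set $I(\T)$ of cells that have been split, which can be any finite set containing the parents of its members. We put $N(\T)=\#I(\T)\approx\#\T-\#\T_0$. The mesh $\T^{(m)}$ is obtained from $\T$ by $m$ rounds of splitting every cell.

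The algorithm works in a class $\mathbb T\ni\T_0$ of admissible meshes, with a routine \textsc{Refine}, such that the following holds.
\begin{itemize}
\item[(M2)] In $\T\in\mathbb T$, the levels of touching cells differ by at most a fixed $\kappa\ge1$. The boundary of each $T\in\T$ is divided into flat faces $e$, each shared with one other cell or contained in $\partial\Omega$, and each star-shaped with respect to a $(d-1)$-ball of radius $\gtrsim h_T$. There is a conforming, shape regular simplicial submesh that resolves the cells and faces, and whose simplices in $T$ have diameter $\gtrsim h_T$.
\item[(M3)] For $\M\subset\T\in\mathbb T$, $\textsc{Refine}(\T,\M)\in\mathbb T$ is a refinement of $\T$ in which all cells of $\M$ are split. If $\T_{\ell+1}=\textsc{Refine}(\T_\ell,\M_\ell)$ for $0\le\ell<L$, then $N(\T_L)\lesssim\sum_{\ell<L}\#\M_\ell$.
\end{itemize}
The submeshes of different meshes need not be related. Conforming bisection of a suitably labelled simplicial mesh satisfies these assumptions \cite{BDD,Stev08}.

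For a general hierarchy one can take the \emph{graded} meshes, in which touching cells differ by at most one level. Then (M2) is the usual shape regularity of polytopal meshes. It holds for quadtrees and octrees, and in two dimensions whenever edge lengths are comparable to the diameters of the adjacent cells. The routine \textsc{Refine} selects the marked cells, recursively selects every cell of $\T$ that touches a selected cell of higher level, and splits all selected cells once. The result is again graded. The next lemma is the closure estimate of \cite{BDD} in this setting.

\begin{lemma}
Under {\rm(M1)}, graded refinement satisfies {\rm(M3)}.
\end{lemma}
\begin{proof}
Choose a point $x_K$ in each cell. If $K$ is split in some step, the chain that selected it leads to a cell $T$ marked in that step with $\lev T\ge\lev K$ and $|x_T-x_K|\lesssim\rho^{\lev K}$. Apply this to the parent of a marked cell $T$ of level $i\ge1$. We get a cell $T^-$, marked in an earlier step, with $\lev T^-\ge i-1$ and $|x_T-x_{T^-}|\lesssim\rho^i$.

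Let $m_i$ be the total number of marked cells of level $i$. Fix $j$, and let $\Gamma_j$ consist of the points $x_T$ for marked $T$ of level $j$ and the segments $[x_T,x_{T^-}]$ for marked $T$ of level greater than $j$. Iterating $T\mapsto T^-$ from a level above $j$ reaches level $j$ exactly. So $\Gamma_j$ has at most $m_j$ components, and its length is $\lesssim\sum_{i>j}m_i\rho^i$. It can therefore be covered by $\lesssim\sum_{i\ge j}m_i\rho^{i-j}$ balls of radius $\rho^j$. Every split cell of level $j$ lies within $C\rho^j$ of $\Gamma_j$, so the number of these cells obeys the same bound. Now sum over $j$.
\end{proof}

Call two cells \emph{adjacent} if one is a child of the other, or if they have the same level and touch. By (M1) this graph has bounded degree. We denote its path distance by $\dist$.

Given $\T\in\mathbb T$, let $\hat K=K$ if $K\in I(\T)$, and otherwise let $\hat K$ be the cell of $\T$ containing $K$. Put $\dep K=\lev K-\lev\hat K$. For adjacent $K,K'$,
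\begin{equation}\label{hat}
\dist(\hat K,\hat K')\le\kappa+1,\qquad|\dep K-\dep K'|\le\kappa .
\end{equation}
This is clear for parent and child, and when both cells are in $I(\T)$. In the remaining cases the levels are equal. If neither cell is in $I(\T)$, then $\hat K$ and $\hat K'$ touch or coincide, and (M2) applies. If only $K$ is in $I(\T)$, then $\hat K'$ touches a cell of $\T$ inside $K$, so $\dep K'\le\kappa$.

We use the following standard facts. On a cell $K$, the Poincar\'e inequality holds, and
\begin{gather}
\|w\|_{\partial K}^2\lesssim h_K^{-1}\|w\|_K^2+\|w\|_K\|\nabla w\|_K,\label{trace}\\
\min_{v\in P_{n+1}(K)}\|\nabla(w-v)\|_K\lesssim\min_{\bq\in[P_n(K)]^d}\|\nabla w-\bq\|_K\qquad(0\le n\le k).\label{taylor}
\end{gather}
The last estimate holds because averaged Taylor polynomials commute with derivatives \cite[Ch.~4]{BS}. It and the Poincar\'e inequality also hold on faces. By \cite{CM}:
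\begin{itemize}
\item[(B)] If $\omega$ is a cell or $\Omega$, each $g\in L^2_0(\omega)$ equals $\nabla\cdot\bw$ for some $\bw\in[H^1_0(\omega)]^d$ with $\|\nabla\bw\|_\omega\lesssim\|g\|_\omega$.
\item[(P)] Each $\bg\in H(\curl;K)$ equals $\nabla\phi+\bw$ with $\phi\in H^1(K)$ and $h_K^{-1}\|\bw\|_K+\|\nabla\bw\|_K\lesssim\|\curl\bg\|_K$.
\end{itemize}
Finally, let $r$ be a piecewise polynomial of degree at most $k+1$ on $\T\in\mathbb T$. Nodal averaging on the submesh \cite{KP} gives a piecewise polynomial $s\in H^1_0(\Omega)$ of degree at most $k+1$ with
\begin{equation}\label{avg}
\sum_{T\in\T}\big(h_T^{-2}\|r-s\|_T^2+\|\nabla(r-s)\|_T^2\big)\lesssim\sum_{T\in\T}h_T^{-1}\|\jump r\|_\pT^2 .
\end{equation}
On boundary faces the jump $\jump r$ means the trace.

\subsection{Finite Element Space}

Let $k\ge1$ and $\T\in\mathbb T$. The subscript $h$ indicates dependence on $\T$. As in \cite{MYZ}, let
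\begin{align*}
V_h&=\{\bv=\{\bv_0,\bv_b\}:\ \bv_0|_T\in[P_k(T)]^d,\ \bv_b|_e\in[P_k(e)]^d\},\\
W_h&=\{w\in L^2_0(\Omega):\ w|_T\in P_k(T)\},
\end{align*}
and let $V_h^0$ be the subspace with $\bv_b=0$ on $\partial\Omega$. With $T_i$ the simplices in $T$, put
\[
\Lambda_k(T)=\{\bq\in H(\operatorname{div};T):\ \bq|_{T_i}\in RT_k(T_i),\ \nabla\cdot\bq\in P_k(T),\ \bq\cdot\bn|_e\in P_k(e)\ \forall e\subset\pT\}.
\]
Let $\Sigma_k(T)\supset[P_k(T)]^{d\times d}$ consist of the matrices with rows in $\Lambda_k(T)$. The weak gradient $\nabla_w\bv|_T\in\Sigma_k(T)$ and the weak divergence $\nabla_w\cdot\bv|_T\in P_k(T)$ are given by
\begin{align*}
(\nabla_w\bv,\tau)_T&=-(\bv_0,\nabla\cdot\tau)_T+\langle\bv_b,\tau\bn\rangle_\pT&&\forall\tau\in\Sigma_k(T),\\
(\nabla_w\cdot\bv,w)_T&=-(\bv_0,\nabla w)_T+\langle\bv_b\cdot\bn,w\rangle_\pT&&\forall w\in P_k(T).
\end{align*}
Let $Q_0,Q_b,\Q_h,\cQ_h$ be the local $L^2$ projections onto $[P_k(T)]^d$, $[P_k(e)]^d$, $\Sigma_k(T)$ and $P_k(T)$, and let $Q_h=\{Q_0,Q_b\}$. For $\by\in[H^1(T)]^d$ and $\bv\in V_h$, the definitions and integration by parts give
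\begin{equation}\label{commute}
\nabla_wQ_h\by=\Q_h\nabla\by,\qquad\nabla_w\cdot Q_h\by=\cQ_h\nabla\cdot\by,\qquad\nabla_w\cdot\bv=\cQ_h\tr\nabla_w\bv .
\end{equation}

\subsection{Velocity Reconstruction Operator}

The next lemma is the cellwise form of results in \cite{MYZ,YZ}. We include a proof that covers both dimensions under (M2).

\begin{lemma}\label{lem:rec}
There is a linear map $\Pi_h:V_h\to H(\operatorname{div};\Omega)$ with $\Pi_h\bv|_T\in\Lambda_k(T)$ and
\begin{equation}\label{rec}
\begin{gathered}
\Pi_h\bv\cdot\bn=\bv_b\cdot\bn\ \text{ on }\pT,\qquad(\Pi_h\bv-\bv_0,\bq)_T=0\quad\forall\bq\in[P_{k-1}(T)]^d,\\
\|\Pi_h\bv-\bv_0\|_T\lesssim h_T^{1/2}\|\bv_0-\bv_b\|_\pT .
\end{gathered}
\end{equation}
In particular $\nabla\cdot\Pi_h\bv=\nabla_w\cdot\bv$. Moreover,
\begin{equation}\label{equiv}
\|\nabla_w\bv\|_T\approx\|\nabla\bv_0\|_T+h_T^{-1/2}\|\bv_0-\bv_b\|_\pT .
\end{equation}
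\end{lemma}
\begin{proof}
Let $g$ belong to $P_k(e)$ on each face of $T$. We construct $Lg\in\Lambda_k(T)$ with normal trace $g$ and orthogonal to $[P_{k-1}(T)]^d$. Define $\delta\in P_k(T)$ by $(\delta,w)_T=\langle g,w\rangle_\pT$ for all $w\in P_k(T)$. Along a spanning tree of the simplices in $T$, choose constant fluxes through the interior facets so that each $T_i$ has total outflow $\int_{T_i}\delta$. There is a piecewise $RT_k$ field $\bq_1$ with these fluxes, normal trace $g$ and divergence $\delta$. It is orthogonal to $\nabla P_k(T)$. Let $\bq_2\in RT_k(T_1)$ have zero normal trace and satisfy $(\bq_2,\bq)_{T_1}=-(\bq_1,\bq)_T$ for $\bq\in[P_{k-1}]^d$. Then $\bq_2$ is orthogonal to $\nabla P_k$, hence divergence free. Put $Lg=\bq_1+\bq_2$. The choices can be made linearly in $g$, with $\|Lg\|_T\lesssim h_T^{1/2}\|g\|_\pT$ by scaling.

Now $\Pi_h\bv=\bv_0+L((\bv_b-\bv_0)\cdot\bn)$ satisfies \eqref{rec}. For \eqref{equiv}, use
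$(\nabla_w\bv,\tau)_T=(\nabla\bv_0,\tau)_T+\langle\bv_b-\bv_0,\tau\bn\rangle_\pT$
and the inverse trace inequality, taking in turn $\tau=\nabla_w\bv$, $\tau=L(\bv_b-\bv_0)$ row by row, and $\tau=\nabla\bv_0$.
\end{proof}

From now on $\Pi_h$ is any operator with the properties in Lemma~\ref{lem:rec}. We also need two liftings. The first is a moment preserving smoother as in \cite{EZ}.

\begin{lemma}\label{lem:lift}
{\rm(a)} For $\bv\in V_h^0$ there is $\by\in[H^1_0(\Omega)]^d$ with $Q_h\by=\bv$ and $\|\nabla\by\|\lesssim\|\nabla_w\bv\|$.

{\rm(b)} If $g\in L^2(T)$ is orthogonal to $P_k(T)$, there is $\bw\in[H^1_0(T)]^d$, orthogonal to $[P_{k-1}(T)]^d$, with $\nabla\cdot\bw=g$ and $\|\nabla\bw\|_T\lesssim\|g\|_T$.
\end{lemma}
\begin{proof}
(a) Let $\bs$ be the average \eqref{avg} of $\bv_0$. For each interior face $e$, add the bubble of one facet in $e$ times a polynomial, so that the moments on $e$ become those of $\bv_b$. Then, for each $T$, add the bubble of one simplex in $T$ times a polynomial, so that the moments on $T$ become those of $\bv_0$. By scaling, the squared $H^1$ seminorm of the corrections is $\lesssim\sum_T(h_T^{-1}\|\bv_b-\bs\|_\pT^2+h_T^{-2}\|\bv_0-\bs\|_T^2)$. Conclude by \eqref{trace}, \eqref{avg} and \eqref{equiv}.

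(b) Take $\bw_1$ from (B). It is orthogonal to $\nabla P_k(T)$. Let $b\ge0$ be a standard smooth bump on the ball in (M1). The form $(b\curl\bq',\curl\bq)_T$ is an inner product on $[P_{k-1}]^d/\nabla P_k$. So there is $\bq'\in[P_{k-1}]^d$ for which $\bw=\bw_1-\curl(b\curl\bq')$ is orthogonal to $[P_{k-1}]^d$. The bound follows by scaling.
\end{proof}

\section{Numerical Scheme}\label{sec:scheme}

\subsection{Finite Element Scheme}

On a fixed mesh we use the scheme of \cite{MYZ}.

\begin{algorithm}\label{alg1}
Find $\bu_h=\{\bu_0,\bu_b\}\in V_h^0$ and $p_h\in W_h$ such that
\begin{align}
(\nu\nabla_w\bu_h,\nabla_w\bv)-(\nabla_w\cdot\bv,p_h)&=(\bbf,\Pi_h\bv)&&\forall\bv\in V_h^0,\label{wg1}\\
(\nabla_w\cdot\bu_h,w)&=0&&\forall w\in W_h.\label{wg2}
\end{align}
\end{algorithm}

This problem is well posed: \eqref{equiv} gives coercivity, and (B) with \eqref{commute} gives the inf-sup condition. Since $\nabla_w\cdot\bu_h\in W_h$, we have $\nabla_w\cdot\bu_h=0$. We abbreviate $\sigma=\nabla\bu$ and $\sigma_h=\nabla_w\bu_h$.

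\subsection{Adaptive Scheme}

On each $T$, let $\br_h\in[P_{k+1}(T)]^d$ minimize $\|\sigma_h-\nabla\br_h\|_T$ and have the same mean as $\bu_0$. For any cell $K$, and for $T\in\T$, define
\begin{align}
\osc_K&=\nu^{-1}h_K^2\min_{\bq\in[P_{k-1}(K)]^d}\|\curl(\bbf-\bq)\|_K,\notag\\
\eta_T^2&=\|\sigma_h-\nabla\br_h\|_T^2+h_T^{-1}\|\jump{\br_h}\|_\pT^2+\osc_T^2 .\label{eta}
\end{align}
The first two terms are of the kind used for mixed methods in \cite{LS}, and the use of $\curl\bbf$ comes from \cite{LMS}. We write $\eta(\M)^2=\sum_{T\in\M}\eta_T^2$ and $\eta=\eta(\T)$.

\begin{algorithm}\label{alg2}
Fix $0<\theta<1$. For $\ell=0,1,\dots$:
\begin{enumerate}
\item Compute $(\bu_\ell,p_\ell)$ by Algorithm~\ref{alg1} on $\T_\ell$, and its estimator $\eta_\ell$. Stop if $\eta_\ell=0$.
\item Choose $\M_\ell\subset\T_\ell$ of minimal cardinality with $\eta_\ell(\M_\ell)^2\ge\theta\eta_\ell^2$.
\item Set $\T_{\ell+1}=\textsc{Refine}(\T_\ell,\M_\ell)$.
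\end{enumerate}
\end{algorithm}

\begin{remark}
If $\bv\in V_h^0$ and $\nabla_w\cdot\bv=0$, then $\Pi_h\bv$ is orthogonal to all gradients. Hence $\bu_h$ and $\eta_T$ depend only on $\nu^{-1}\bbf$ modulo gradients, that is, only on $\bu$. With a fixed rule for ties, the same is true of the whole sequence of meshes.
\end{remark}

We measure the quality of an arbitrary mesh $\cS$, admissible or not, by
\begin{equation}\label{E}
E(\cS)=\sum_{K\in\cS}E_K,\qquad E_K=\min_{\bv\in[P_{k+1}(K)]^d}\|\nabla(\bu-\bv)\|_K^2+\osc_K^2 .
\end{equation}
The gain $g_K=E_K-\sum_{K'\text{ child of }K}E_{K'}$ is nonnegative, and
\begin{equation}\label{gain}
E(\cS)=E(\T_0)-\sum_{K\in I(\cS)}g_K .
\end{equation}

\section{Main Results}\label{sec:main}

Until Section~\ref{sec:opt}, we fix $\T\in\mathbb T$ and write
\[
E=E(\T),\qquad G=\nabla_w(Q_h\bu-\bu_h)=\Q_h\sigma-\sigma_h .
\]
Since $\Sigma_k(T)$ contains $\nabla[P_{k+1}(T)]^d$, we have $\|\sigma-\Q_h\sigma\|_T^2\le E_T$.

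\subsection{Error Equations}

Take $\bv=Q_h\by$ in \eqref{wg1}, use \eqref{commute}, and subtract the result from the weak form of \eqref{pde1}. This gives
\begin{equation}\label{ee}
\nu(\sigma-\sigma_h,\nabla\by)-(p-p_h,\nabla\cdot\by)=(\bbf,\by-\Pi_hQ_h\by)\qquad\forall\by\in[H^1_0(\Omega)]^d .
\end{equation}
The next lemma controls the right-hand side by the curl of the load.

\begin{lemma}\label{lem:data}
Let $\bxi\in H(\operatorname{div};\Omega)$ be divergence free and piecewise $H^1$ on the submesh, with $\bxi\cdot\bn=0$ on $\partial\Omega$. Suppose that $\bxi$ is orthogonal to $[P_{k-1}(T)]^d$ on each cell and that $\bxi\cdot\bn$ is orthogonal to $P_k(e)$ on each face. Then
\[
|(\bbf,\bxi)|\lesssim\nu\sum_{T\in\T}\osc_T\big(h_T^{-1}\|\bxi\|_T+h_T^{-1/2}\|\bxi\cdot\bn\|_\pT\big).
\]
\end{lemma}
\begin{proof}
Let $\bq_T$ attain the minimum in $\osc_T$. By (P) and \eqref{trace}, $\bbf=\bq_T+\nabla\phi_T+\bw_T$ on $T$, with
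\[
h_T\|\bw_T\|_T+h_T^{3/2}\|\bw_T\|_\pT\lesssim\nu\osc_T .
\]
Integration by parts gives
\[
(\bbf,\bxi)=\sum_T(\bw_T,\bxi)_T+\sum_{e\text{ interior}}\langle\jump\phi,\bxi\cdot\bn\rangle_e .
\]
Since $\bbf\in H(\curl;\Omega)$ has no tangential jump, the distributional surface gradient of $\jump\phi$ on $e$ is the tangential part of $-\jump\bq-\jump\bw$. Thus $\jump\phi\in H^1(e)$. By \eqref{taylor} and the Poincar\'e inequality on $e$, its $L^2(e)$ distance from $P_k(e)$ is $\lesssim h_T\|\jump\bw\|_e$. The orthogonality of $\bxi\cdot\bn$ completes the proof.
\end{proof}

Define
\[
|\by|_{*,T}=\min_{{\bf a}\in[P_1(T)]^d}\big(h_T^{-1}\|\by-{\bf a}\|_T+h_T^{-1/2}\|\by-{\bf a}\|_\pT\big).
\]
As $k\ge1$, the projections $Q_0$ and $Q_b$ reproduce affine fields. So \eqref{rec}, \eqref{trace} and the Poincar\'e inequality give
\begin{equation}\label{star}
h_T^{-1}\|\by-\Pi_hQ_h\by\|_T+h_T^{-1/2}\|(\by-\Pi_hQ_h\by)\cdot\bn\|_\pT\lesssim|\by|_{*,T}\lesssim\|\nabla\by-\overline{\nabla\by}_T\|_T .
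\end{equation}
Let $Y=\{\by\in[H^1_0(\Omega)]^d:\cQ_h\nabla\cdot\by=0\}$.

\begin{lemma}
If $\by\in[H^1_0(\Omega)]^d$ and $\nabla\cdot\by\in W_h$, then
\begin{equation}\label{cons1}
|(\sigma-\sigma_h,\nabla\by)-\nu^{-1}(p-p_h,\nabla\cdot\by)|\lesssim\sum_{T\in\T}\osc_T|\by|_{*,T}.
\end{equation}
If $\by\in Y$, then
\begin{equation}\label{cons2}
|(G,\nabla\by)|\lesssim\sum_{T\in\T}E_T^{1/2}\|\nabla\by-\overline{\nabla\by}_T\|_T .
\end{equation}
\end{lemma}
\begin{proof}
In the first case $\bxi=\by-\Pi_hQ_h\by$ satisfies the hypotheses of Lemma~\ref{lem:data}, by \eqref{commute} and \eqref{rec}. So \eqref{cons1} follows from \eqref{ee} and \eqref{star}.

Let $\by\in Y$ and $\beta_T=\|\nabla\by-\overline{\nabla\by}_T\|_T$. Lemma~\ref{lem:lift}(b), applied on each cell, gives $\bw$ with $\nabla\cdot\bw=\nabla\cdot\by$. Since $\nabla\cdot\by$ has mean zero on $T$, we have $h_T^{-1}\|\bw\|_T+\|\nabla\bw\|_T\lesssim\beta_T$. Test \eqref{pde1} with $\bw$ and subtract from \eqref{ee}. Using $(p_h,\nabla\cdot\by)=0$, we obtain
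\[
(G,\nabla\by)=(\Q_h\sigma-\sigma,\nabla\by)+(\sigma,\nabla\bw)+\nu^{-1}(\bbf,\by-\bw-\Pi_hQ_h\by).
\]
In the first term we may subtract $\overline{\nabla\by}_T$ on each cell. In the second we may subtract from $\sigma$ any $\nabla\bv$ with $\bv\in[P_{k+1}(T)]^d$, because $(\Delta\bv,\bw)_T=0$. Lemma~\ref{lem:data} and \eqref{star} apply to the third. Each term is therefore $\lesssim\sum_TE_T^{1/2}\beta_T$.
\end{proof}

\subsection{Error Estimates in Energy Norm}

For $\M\subset\T$, let $\M^+$ consist of the cells of $\M$ and their face neighbors.

\begin{lemma}\label{lem:eff}
For every $\M\subset\T$ and every $\bz\in[H^1_0(\Omega)]^d$,
\[
\eta(\M)^2\lesssim\sum_{T\in\M^+}\big(E_T+\|G-\overline G_T\|_T^2+\|\sigma_h-\nabla\bz\|_T^2\big).
\]
\end{lemma}
\begin{proof}
Since $\sigma_h=\Q_h\sigma-G$ and constant matrices are gradients,
\[
\|\sigma_h-\nabla\br_h\|_T\le E_T^{1/2}+\|G-\overline G_T\|_T .
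\]
On $T$, the weak function $\bu_h-Q_h\br_h$ has weak gradient $\sigma_h-\nabla\br_h$, and its interior part has mean zero. By \eqref{equiv}, \eqref{trace} and the Poincar\'e inequality,
\[
h_T^{-1/2}\|\bu_b-Q_b\br_h\|_\pT\lesssim\|\sigma_h-\nabla\br_h\|_T .
\]
This bounds the mean of $\jump{\br_h}$ on each face, because $\bu_b$ is single valued and vanishes on $\partial\Omega$. Also $\jump{\br_h}=\jump{\br_h-\bz}$. So the part of the jump with mean zero has norm $\lesssim\sum h_T^{1/2}\|\nabla(\br_h-\bz)\|_T$, summed over the cells at that face. The triangle inequality finishes the proof.
\end{proof}

\begin{theorem}\label{thm:equiv}
For every $\T\in\mathbb T$,
\begin{equation}\label{P1}
\|\sigma-\sigma_h\|^2+\nu^{-2}\|\cQ_hp-p_h\|^2\lesssim E(\T)\approx\eta^2 .
\end{equation}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:lift}(a) to $Q_h\bu-\bu_h$. By \eqref{commute}, this gives $\by$ with
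\begin{equation}\label{y}
\by\in Y,\qquad\Q_h\nabla\by=G,\qquad\|\nabla\by\|\lesssim\|G\| .
\end{equation}
By \eqref{cons2}, $\|G\|^2=(G,\nabla\by)\lesssim E^{1/2}\|G\|$. Hence $\|G\|^2+\|\sigma-\sigma_h\|^2\lesssim E$. The pressure bound follows from \eqref{cons1}, with a test function from (B) whose divergence is $\cQ_hp-p_h$. Lemma~\ref{lem:eff} with $\bz=\bu$ gives $\eta^2\lesssim E$.

For the converse, let $\bs$ be the average \eqref{avg} of $\br_h$. By \eqref{commute}, $\nabla\cdot\br_h=\cQ_h\tr(\nabla\br_h-\sigma_h)$ on each cell. Therefore, with $\nabla\br_h$ taken cellwise,
\begin{equation}\label{s}
\|\nabla\bs-\nabla\br_h\|+\|\sigma_h-\nabla\bs\|+\|\nabla\cdot\bs\|\lesssim\eta .
\end{equation}
Correcting $\bu-\bs$ by (B), we find a divergence free $\bz\in[H^1_0(\Omega)]^d$ with $\|\sigma-\sigma_h-\nabla\bz\|\lesssim\eta$. By \eqref{cons1}, $(\sigma-\sigma_h,\nabla\bz)\lesssim\eta\|\nabla\bz\|$. It follows that $\|\sigma-\sigma_h\|\lesssim\eta$. Choosing $\bv=\br_h$ in \eqref{E} gives $E\lesssim\eta^2$.
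\end{proof}

\subsection{A Commutator Estimate}\label{sec:comm}

Let $A_j$ be the $L^2$ projection onto piecewise constants on $\cP_j$. For $K\in\cP_j$ put $\Delta_K=1_K(A_{j+1}-A_j)$ if $j\ge1$, and $\Delta_K=1_KA_1$ if $j=0$. These are mutually orthogonal projections whose sum is the identity. The mean of a gradient is a boundary integral, so
\begin{equation}\label{haar}
\|\Delta_K\nabla w\|^2\lesssim h_K^{-1}\sum_{K'\text{ child of }K}\|w\|_{\partial K'}^2 .
\end{equation}
Given numbers $0\le\chi_K\le1$, define the Haar multiplier $\cH=\sum_K\chi_K\Delta_K$. It is self-adjoint, and $\|\cH g\|^2\le(g,\cH g)\le\|g\|^2$. It acts entrywise on vectors and matrices, so it commutes with the matrix trace. If $\chi$ varies slowly, then $\cH$ almost preserves gradients.

\begin{lemma}\label{lem:comm}
Suppose that $|\chi_K-\chi_{K'}|\le\varepsilon$ for all adjacent cells. For each $z\in H^1_0(\Omega)$ there is $y\in H^1_0(\Omega)$ with
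\[
\|\cH\nabla z-\nabla y\|\lesssim\varepsilon\|\nabla z\| .
\]
\end{lemma}
\begin{proof}
We first decompose $z$ into scales. Extend $z$ by zero. Let $\psi$ be a smooth radial mollifier supported in the unit ball, and let $\psi_j$ be its rescaling to radius $\rho^j$. Let $\delta(x)$ be the Euclidean distance to $\mathbb R^d\setminus\Omega$. Put
\[
S_jz=\psi_j*z-\psi_j*(1_{\{\delta\le3\rho^j\}}z),\qquad z_0=S_0z,\qquad z_j=S_jz-S_{j-1}z\quad(j\ge1).
\]
Then $z_j$ is smooth and supported in $\{\delta\ge2\rho^j\}$. Hardy's inequality gives
\[
\sum_j\rho^{-2j}\|z\|_{\{\delta\le3\rho^j\}}^2\lesssim\|z/\delta\|_\Omega^2\lesssim\|\nabla z\|^2 .
\]
In particular $S_jz\to z$ in $H^1$. The Fourier transform of $\psi_j-\psi_{j-1}$ is $O(\min\{t^2,t^{-2}\})$, where $t=\rho^j|\xi|$. Plancherel's theorem and the last display thus yield
\begin{equation}\label{cj}
\sum_jc_j^2\lesssim\|\nabla z\|^2,\qquad c_j=\rho^{-j}\|z_j\|+\|\nabla z_j\|+\rho^j\|\nabla^2z_j\| .
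\end{equation}

Next we smooth the multiplier. Let $\chi_j=\sum_{K\in\cP_j}\chi_K1_K$ and $\varphi_j=\psi_j*\chi_j$. A ball of radius $\rho^j$ centered in the support of $z_j$ lies in $\Omega$. The cells of $\cP_j$ that meet it are bounded in number and connected by adjacency, so $\chi_j$ oscillates by $O(\varepsilon)$ on it. Also $|\chi_i-\chi_j|\le\varepsilon|i-j|$ almost everywhere. Hence, on the support of $z_j$,
\begin{equation}\label{phi}
|\chi_i-\varphi_j|\lesssim\varepsilon(1+|i-j|),\qquad\rho^j|\nabla\varphi_j|+\rho^{2j}|\nabla^2\varphi_j|\lesssim\varepsilon .
\end{equation}

Let $R_j=\cH\nabla z_j-\nabla(\varphi_jz_j)$. For $K\in\cP_i$ we have $\Delta_KR_j=\Delta_K\nabla w$ with $w=(\chi_K-\varphi_j)z_j$. If $i>j$, the Poincar\'e inequality gives $\|\Delta_K\nabla w\|\lesssim\rho^i\|\nabla^2w\|_K$. If $i\le j$, then \eqref{haar} and \eqref{trace} give
\[
\|\Delta_K\nabla w\|^2\lesssim\rho^{j-i}\big(\rho^{-2j}\|w\|_K^2+\|\nabla w\|_K^2\big).
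\]
In both cases \eqref{phi} implies
\[
\Big(\sum_{K\in\cP_i}\|\Delta_KR_j\|^2\Big)^{1/2}\lesssim\varepsilon(1+|i-j|)\rho^{|i-j|/2}c_j .
\]
By orthogonality in $i$, Young's inequality for sequences and \eqref{cj}, we get $\|\sum_{j\le J}R_j\|\lesssim\varepsilon\|\nabla z\|$ for all $J$. So the distance from $\cH\nabla S_Jz$ to the closed subspace $\nabla H^1_0(\Omega)$ is $\lesssim\varepsilon\|\nabla z\|$. Let $J\to\infty$.
\end{proof}

\subsection{Localized Error Estimates}

We apply Lemma~\ref{lem:comm} twice. The first application localizes the bound $\eta^2\lesssim E$.

\begin{theorem}\label{thm:loc}
Let $\T\in\mathbb T$, $\M\subset\T$, $0<\varepsilon\le1$ and $D=\varepsilon^{-1}+\kappa+1$. Then, with a constant independent of $\varepsilon$,
\begin{equation}\label{P2}
\eta(\M)^2\lesssim\varepsilon E(\T)+\varepsilon^{-1}\sum_{T\in\T,\ \dist(T,\M)\le D}E_T .
\end{equation}
\end{theorem}
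\begin{proof}
Denote the last sum by $E_{\rm loc}$, and take
\begin{equation}\label{chi1}
\chi_K=\max\{0,\ 1-\varepsilon\dist(\hat K,\M^+)\}.
\end{equation}
By \eqref{hat}, $\chi$ changes by at most $(\kappa+1)\varepsilon$ between adjacent cells. It equals one on $\M^+$ and vanishes on the cells of $\T$ that do not contribute to $E_{\rm loc}$.

The operator $\cH$ maps piecewise constants on $\T$ to piecewise constants on $\T$. On functions supported in one $T\in\T$ with mean zero, it is multiplication by $\chi_T$. Consequently
\begin{equation}\label{frozen}
\cH g-\chi_Tg\ \text{ is constant on }T,\qquad\cH\Q_h=\Q_h\cH,\qquad\cH\cQ_h=\cQ_h\cH .
\end{equation}
The last two identities hold because $\Q_h$ and $\cQ_h$ are cellwise orthogonal projections that preserve constants.

Take $\by$ from \eqref{y}, so that $\|\nabla\by\|\lesssim E^{1/2}$. Lemma~\ref{lem:comm} gives $\tilde\by\in[H^1_0(\Omega)]^d$ with $\|\nabla\tilde\by-\cH\nabla\by\|\lesssim\varepsilon E^{1/2}$. Since $\cQ_h\tr\cH\nabla\by=\cH\cQ_h\nabla\cdot\by=0$, we have $\|\cQ_h\nabla\cdot\tilde\by\|\lesssim\varepsilon E^{1/2}$. Subtracting a field from (B) with divergence $\cQ_h\nabla\cdot\tilde\by$, we obtain
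\[
\by_1\in Y,\qquad\|\nabla\by_1-\cH\nabla\by\|\lesssim\varepsilon E^{1/2}.
\]
Now \eqref{frozen} and \eqref{cons2} give
\begin{align*}
\|\cH G\|^2&\le(G,\cH G)=(G,\cH\nabla\by)\le(G,\nabla\by_1)+C\varepsilon E\\
&\lesssim\sum_{T\in\T}\chi_TE_T^{1/2}\|\nabla\by\|_T+\varepsilon E
\lesssim E_{\rm loc}^{1/2}E^{1/2}+\varepsilon E\lesssim\varepsilon E+\varepsilon^{-1}E_{\rm loc}.
\end{align*}

It remains to bound $\eta(\M)$ in terms of $\cH G$. Let $T\in\M^+$. By \eqref{frozen}, $\nabla\by-\cH\nabla\by$ is constant on $T$, so it agrees there with its projection $G-\cH G$. Hence $\|G-\overline G_T\|_T\le\|\cH G\|_T$. Moreover, with $\bz=\bu-\by+\by_1$,
\[
\sigma_h-\nabla\bz=(\Q_h\sigma-\sigma)-\cH G+(\cH\nabla\by-\nabla\by_1)\qquad\text{on }T .
\]
Lemma~\ref{lem:eff} yields $\eta(\M)^2\lesssim E_{\rm loc}+\|\cH G\|^2+\varepsilon^2E$, and \eqref{P2} follows.
\end{proof}

The second application shows that only a small part of $E$ lies at scales far below the mesh.

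\begin{theorem}\label{thm:sat}
For all $\T\in\mathbb T$ and $m\ge1$,
\begin{equation}\label{P3}
E(\T^{(m)})\lesssim m^{-1/2}E(\T).
\end{equation}
\end{theorem}
\begin{proof}
This time take
\begin{equation}\label{chi2}
\chi_K=\min\{1,\ (\dep K)/m\}.
\end{equation}
By \eqref{hat}, Lemma~\ref{lem:comm} applies with $\varepsilon=\kappa/m$. Since $\chi=0$ on $I(\T)\cup\T$, the operator $\cH$ acts on each cell of $\T$ separately.

Let $A^{(i)}$ be the $L^2$ projection onto piecewise constants on $\T^{(i)}$, and let $g$ be a piecewise polynomial of degree at most $k+1$ on the submesh. The cells of $\T^{(i)}$ in $T$ that meet a facet of the submesh have total volume $\lesssim\rho^i|T|$. On the others, $g$ oscillates by $O(\rho^i\|g\|_{L^\infty(T)})$. With the inverse inequality, this gives
\begin{equation}\label{poly}
\|g-A^{(i)}g\|_T^2\lesssim\rho^i\|g\|_T^2 .
\end{equation}
For $\tau\in H^1(T)$, the Poincar\'e inequality gives $\|\tau-A^{(i)}\tau\|_T\lesssim\rho^ih_T\|\nabla\tau\|_T$. These two quantities bound the Haar terms of depth $i$. As $\sum_i(i/m)^2\rho^i\lesssim m^{-2}$, we conclude that
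\begin{equation}\label{small}
\|\cH g\|_T\lesssim m^{-1}\|g\|_T,\qquad\|\cH\tau\|_T\lesssim m^{-1}h_T\|\nabla\tau\|_T .
\end{equation}

Let $\bs$ be as in \eqref{s} and $\bw=\bu-\bs$, so that $\|\nabla\bw\|\lesssim E^{1/2}$. By \eqref{small}, $\tr\cH\nabla\bw=-\cH\nabla\cdot\bs$ has norm $\lesssim m^{-1}E^{1/2}$. Lemma~\ref{lem:comm} and (B) therefore give a divergence free $\bz\in[H^1_0(\Omega)]^d$ with
\begin{equation}\label{z}
\|\nabla\bz-\cH\nabla\bw\|\lesssim m^{-1}E^{1/2}.
\end{equation}
By (B) on $T$, the symmetry of $\cH$ and \eqref{small},
\[
\|\bz-\overline\bz_T\|_T\lesssim\sup_{\tau\in[H^1_0(T)]^{d\times d}}\frac{(\nabla\bz,\tau)_T}{\|\nabla\tau\|_T}\lesssim h_T\big(\|\nabla\bz-\cH\nabla\bw\|_T+m^{-1}\|\nabla\bw\|_T\big).
\]
Together with \eqref{trace} and $\|\nabla\bz\|\lesssim E^{1/2}$, this implies
\begin{equation}\label{zsmall}
\sum_{T\in\T}\big(h_T^{-2}\|\bz-\overline\bz_T\|_T^2+h_T^{-1}\|\bz-\overline\bz_T\|_\pT^2\big)\lesssim m^{-1}E .
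\end{equation}
So \eqref{cons1} gives $|(\sigma-\sigma_h,\nabla\bz)|\lesssim m^{-1/2}E$. Using also \eqref{z} and \eqref{small}, we find
\begin{align*}
\|\nabla\bw-A^{(m)}\nabla\bw\|^2&\le(\nabla\bw,\cH\nabla\bw)\\
&=(\sigma-\sigma_h,\cH\nabla\bw)+(\cH(\sigma_h-\nabla\bs),\nabla\bw)\lesssim m^{-1/2}E .
\end{align*}

Finally, $\sigma-\nabla\br_h=\nabla\bw+(\nabla\bs-\nabla\br_h)$, and \eqref{poly} applies to the second term. Thus the field $\nabla\br_h+A^{(m)}(\sigma-\nabla\br_h)$ approximates $\sigma$ with squared error $\lesssim m^{-1/2}E$. On each cell of $\T^{(m)}$ it is the gradient of a polynomial of degree $k+1$. The squared oscillations on $\T^{(m)}$ sum to $O(\rho^{4m}E)$. This proves \eqref{P3}.
\end{proof}

\subsection{Linear Convergence and Instance Optimality}\label{sec:opt}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Assume {\rm(M1)--(M3)}, $k\ge1$ and $0<\theta<1$. There are $C\ge1$ and $0<q<1$, depending only on $\Omega$, $k$, $\theta$ and the constants in {\rm(M1)--(M3)}, such that Algorithm~\ref{alg2} has the following properties for all $\nu>0$ and $\bbf\in H(\curl;\Omega)$.
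\begin{itemize}
\item[\rm(a)] $E(\T_{\ell+j})\le Cq^jE(\T_\ell)$ for all $\ell,j\ge0$.
\item[\rm(b)] For every $\ell$ and every mesh $\cS$, admissible or not, with $N(\cS)\le N(\T_\ell)/C$,
\[
\|\nabla\bu-\nabla_w\bu_\ell\|^2+\nu^{-2}\|\cQ_hp-p_\ell\|^2+\eta_\ell^2\le C\,E(\cS).
\]
\end{itemize}
\end{theorem}

\begin{proof}
In this proof constants may depend on $\theta$. We use only (M3), \eqref{gain}, \eqref{P1}, \eqref{P2}, \eqref{P3}, and the fact that a ball of radius $R$ for $\dist$ contains at most $C(R)$ cells. Write $E_\ell=E(\T_\ell)$ and $I_\ell=I(\T_\ell)$. The sequence $E_\ell$ is nonincreasing. If the algorithm stops, we set $E_\ell=0$ from then on.

\emph{Step 1: linear convergence.} By the marking criterion and \eqref{P1}, $E_\ell\lesssim\eta_\ell(\M_\ell)^2$. Fix $\varepsilon$ so small that the first term of \eqref{P2} can be absorbed. Then for every $m\ge1$, with a constant independent of $m$,
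\[
E_\ell\lesssim\sum_{T\in\T_\ell,\ \dist(T,\M_\ell)\le D}E_T\ \le\ E(\T_\ell^{(m)})+\sum_{K\notin I_\ell,\ \dist(K,\M_\ell)\le D+m}g_K .
\]
The second inequality comes from expanding each $E_T$ through $m$ generations. By \eqref{P3} we can fix $m$ so that $E(\T_\ell^{(m)})$ is absorbed as well.

A marked cell is split, so the sets $\M_\ell$ are pairwise disjoint. Hence a given $K$ satisfies $\dist(K,\M_\ell)\le D+m$ for at most $C(D+m)$ indices $\ell$. Summing over $\ell\ge n$ and using $I_\ell\supset I_n$ gives
\[
\sum_{\ell\ge n}E_\ell\le C_1\sum_{K\notin I_n}g_K\le C_1E_n .
\]
So the tails of the series decrease at least by the factor $1-1/C_1$ in each step. This proves (a).

\emph{Step 2: comparison with a better mesh.} We claim that there is $0<c<1$ such that, for every mesh $\cS$ and every $\ell$ with $E_\ell>0$,
\begin{equation}\label{compare}
E(\cS)\le cE_\ell\quad\Longrightarrow\quad\#\M_\ell\lesssim\#\big(I(\cS)\setminus I_\ell\big).
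\end{equation}
Let $A=I(\cS)\setminus I_\ell$. For a new $\varepsilon$ and the corresponding $D$, let $\M'$ be the set of $T\in\T_\ell$ with $\dist(T,A)>D$. A cell of $\T_\ell$ within distance $D$ of $\M'$ is not in $A$. It is therefore a cell of the mesh with split set $I(\cS)\cup I_\ell$, whose error is at most $E(\cS)$ by \eqref{gain}. So \eqref{P2} and \eqref{P1} give
\[
\eta_\ell(\M')^2\le C_2(\varepsilon+c/\varepsilon)\,\eta_\ell^2 ,
\]
with $C_2$ independent of $\varepsilon$ and $c$. Fix $\varepsilon<1$ with $2C_2\varepsilon\le1-\theta$, and put $c=\varepsilon^2$. Then $\T_\ell\setminus\M'$ satisfies the marking criterion. It has at most $C(D)\#A$ elements, and the minimality of $\M_\ell$ gives \eqref{compare}.

\emph{Step 3: the number of marked cells.} For $\lambda\ge0$ and $t>0$ define
\[
F(\lambda)=\min_\cS\big(N(\cS)+\lambda E(\cS)\big),\qquad\Phi(t)=\max_{\lambda\ge0}\big(F(\lambda)-\lambda t\big).
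\]
For bounded $\lambda$ only finitely many meshes compete, so the minimum exists and $F$ is continuous. By \eqref{P3} some mesh has $E(\cS)<t$, so $F(\lambda)-\lambda t\to-\infty$ and the maximum exists. The function $\Phi$ is nonnegative and nonincreasing, and
\begin{equation}\label{Phi}
E(\cS)\le t\quad\Longrightarrow\quad\Phi(t)\le N(\cS).
\end{equation}

Let $t=cE_\ell>0$, and let $\lambda$ attain the maximum in $\Phi(t)$. We have $\lambda>0$, because $F(\mu)=\mu E_0>\mu t$ for small $\mu>0$. Let $\cS_*$ attain the minimum in $F(2\lambda)$. Then
\[
\lambda E(\cS_*)\le F(2\lambda)-F(\lambda)\le\lambda t,
\]
so \eqref{compare} applies to $\cS_*$. Put $A=I(\cS_*)\setminus I_\ell$, and compare $\cS_*$ with the mesh whose split set is $I(\cS_*)\cap I_\ell$. By the minimality of $\cS_*$ and \eqref{gain},
\[
\#A\le2\lambda\sum_{K\in A}g_K\le2\lambda E_\ell=2\lambda t/c .
\]
On the other hand, $\Phi(t/2)\ge F(\lambda)-\lambda t/2=\Phi(t)+\lambda t/2$. Therefore
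\begin{equation}\label{count}
\#\M_\ell\lesssim\Phi(cE_\ell/2)-\Phi(cE_\ell).
\end{equation}

\emph{Step 4: summation.} By (a) there is a fixed $J$ with $E_{\ell+J}\le E_\ell/2$ for all $\ell$. Let $E_L>0$. For $\ell+J\le L$ we have $\Phi(cE_\ell/2)\le\Phi(cE_{\ell+J})$, so the bounds \eqref{count} telescope along each residue class modulo $J$. With (M3),
\[
N(\T_L)<N(\T_{L+1})\le C_3\,\Phi(cE_L/2).
\]
If $N(\cS)\le N(\T_L)/C_3$, then \eqref{Phi} forces $E(\cS)>cE_L/2$. Now (b) follows from \eqref{P1}. If $E_L=0$, it follows from \eqref{P1} directly.
\end{proof}

In particular, if some sequence of meshes achieves $E(\cS)^{1/2}=O(N(\cS)^{-s})$ for all sizes, then Algorithm~\ref{alg2} achieves the rate $s$, however poorly the pressure can be approximated.

\begin{remark}
The oscillation in $E(\cS)$ can be replaced by one of any higher order. Fix $n\ge k$ and let $\pi_n$ be the $L^2(K)$ projection onto polynomials of degree $n$. Let $\bv$ attain the minimum in \eqref{E}, put $\bg=\pi_n\curl(\bbf+\nu\Delta\bv)$, and let $b$ be the bump from Lemma~\ref{lem:lift}. Testing \eqref{pde1} with $\curl(b\bg)$ gives
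\[
(\curl(\bbf+\nu\Delta\bv),b\bg)_K=\nu(\nabla(\bu-\bv),\nabla\curl(b\bg))_K .
\]
By inverse estimates, with a constant that also depends on $n$,
\[
\osc_K\lesssim\|\nabla(\bu-\bv)\|_K+\nu^{-1}h_K^2\|\curl\bbf-\pi_n\curl\bbf\|_K .
\]
So if $\curl\bbf$ is a piecewise polynomial on $\T_0$, Theorem~\ref{thm:main} holds with no oscillation on the right-hand side.
\end{remark}

\section{Application to Conforming Finite Elements}\label{sec:conf}

The argument also applies to the model problem of adaptive finite element theory. Let $d\ge2$ be arbitrary; the proofs of Lemma~\ref{lem:comm} and Theorem~\ref{thm:main} do not use the dimension. Let $\mathbb T$ be the conforming bisection refinements of a simplicial mesh labelled as in \cite{Stev08}, so that (M1)--(M3) hold with $\rho=2^{-1/d}$. Let $u\in H^1_0(\Omega)$ solve $-\Delta u=f\in L^2(\Omega)$. Let $u_h$ be its Galerkin approximation by continuous elements of degree $k+1$, where now $k\ge0$. Put
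\begin{align*}
\eta_T^2&=h_T^2\|f+\Delta u_h\|_T^2+h_T\|\jump{\nabla u_h\cdot\bn}\|_{\pT\cap\Omega}^2,\\
E_K&=\min_{v\in P_{k+1}(K)}\|\nabla(u-v)\|_K^2+h_K^2\min_{g\in P_k(K)}\|f-g\|_K^2 .
\end{align*}

\begin{theorem}\label{thm:conf}
For every $0<\theta<1$, the loop of Algorithm~\ref{alg2} with this method and estimator converges linearly. Moreover, there is $C$ independent of $f$ and $\ell$ such that
\[
\|\nabla(u-u_\ell)\|^2+\eta_\ell^2\le C\,E(\cS)\qquad\text{whenever }N(\cS)\le N(\T_\ell)/C .
\]
\end{theorem}
\begin{proof}
It suffices to verify the analogues of \eqref{P1}, \eqref{P2} and \eqref{P3}. Let $G=\nabla(u-u_h)$. Veeser's theorem \cite{Veeser}, combined with \eqref{taylor}, states that for $y\in H^1_0(\Omega)$,
\begin{equation}\label{veeser}
\min_{v_h}\|\nabla(y-v_h)\|^2\lesssim\sum_{T\in\T}\min_{\bq\in[P_k(T)]^d}\|\nabla y-\bq\|_T^2 ,
\end{equation}
where $v_h$ runs over the finite element space. Together with the standard upper and lower bounds for the residual estimator \cite{Verfurth}, this gives $\|G\|^2\lesssim E\approx\eta^2$.

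To prove \eqref{P2}, use the multiplier \eqref{chi1}. Lemma~\ref{lem:comm} gives $y\in H^1_0(\Omega)$ with $\|\nabla y-\cH G\|\lesssim\varepsilon E^{1/2}$. By \eqref{frozen}, $\cH G-\chi_T\nabla u\in[P_k(T)]^d$ on each $T$. Galerkin orthogonality and \eqref{veeser} yield
\[
\|\cH G\|^2\le(G,\nabla y)+C\varepsilon E\lesssim E^{1/2}E_{\rm loc}^{1/2}+\varepsilon E .
\]
The bubble functions in the lower bound of \cite{Verfurth}, summed over $\M$, give $b\in H^1_0(\Omega)$ supported in the cells of $\M^+$ such that
\[
\eta(\M)\lesssim(G,\nabla b)+E_{\rm loc}^{1/2},\qquad\sum_T\beta_T^2\lesssim1,\qquad\beta_T^2=h_T^{-2}\|b\|_T^2+\|\nabla b\|_T^2 .
\]
If $K\notin I(\T)$, then either $\chi_K=1$ or $b=0$ on $K$. If $K$ is the ancestor of $T\in\M^+$ that lies $i$ levels above $T$, then $1-\chi_K\le\varepsilon i$. By \eqref{haar} and \eqref{trace},
\[
\|\nabla b-\cH\nabla b\|^2\lesssim\sum_{K\in I(\T)}(1-\chi_K)^2\sum_{T\in\M^+,\,T\subset K}\frac{h_T}{h_K}\beta_T^2\lesssim\varepsilon^2\sum_{i\ge1}i^2\rho^i\lesssim\varepsilon^2 .
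\]
Thus $(G,\nabla b)\lesssim\|\cH G\|+\varepsilon E^{1/2}$, and \eqref{P2} follows.

To prove \eqref{P3}, use the multiplier \eqref{chi2}, and take $z\in H^1_0(\Omega)$ with $\|\nabla z-\cH G\|\lesssim m^{-1}E^{1/2}$. The derivation of \eqref{zsmall} applies to $z$ unchanged. Let $v_h$ be the average \eqref{avg} of the piecewise constant function $\overline z$. Since $\jump{\overline z}=\jump{\overline z-z}$, the bound \eqref{zsmall} remains true with $\overline z_T$ replaced by $v_h$. Cellwise integration by parts gives
\[
(G,\nabla z)=(G,\nabla(z-v_h))\lesssim\eta\,m^{-1/2}E^{1/2}.
\]
Hence $\|G-A^{(m)}G\|^2\le(G,\cH G)\lesssim m^{-1/2}E$. On each cell of $\T^{(m)}$, the field $\nabla u_h+A^{(m)}G$ is the gradient of a polynomial of degree $k+1$. The data terms on $\T^{(m)}$ sum to $O(\rho^{2m}E)$. This proves \eqref{P3}.
\end{proof}

\section{Conclusion Remark}\label{sec:concl}

We have shown that the stabilizer free, pressure robust WG method, refined by D\"orfler marking with any parameter $0<\theta<1$, converges linearly and is instance optimal for the velocity on hierarchical polytopal meshes in two and three dimensions. The localized estimate \eqref{P2} takes the place of both quasi-orthogonality and discrete reliability. It involves only one mesh at a time, which is why the discrete spaces need not be nested.

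The analysis has some limits. The WG result excludes $k=0$, because \eqref{star} requires the reconstruction to reproduce affine fields. The refinement is isotropic, and the discrete problems and data terms are assumed to be computed exactly. The constants deteriorate as $\theta$ approaches $0$ or $1$, and we have not examined their size numerically. Any other scheme for which \eqref{P1}, \eqref{P2} and \eqref{P3} can be verified inherits Theorem~\ref{thm:main}; hybrid high order, hybridizable discontinuous Galerkin and virtual element methods are natural candidates.

\end{document}
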